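\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Cf}{\mathbb C_p^\flat}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
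\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\Thetabar}{\overline\Theta}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title[Mazur's dimension conjecture]{Global deformation rings and Mazur's dimension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $p$ be an odd prime, $F$ a number field and $G$ a generalised reductive group with Borel subgroup $B$. We show that the special fibre of the deformation ring of any mod $p$ $G$-pseudocharacter of $\Gal(F_S/F)$ has dimension at most $[F:\QQ]\dim B$. This proves Mazur's dimension conjecture, with fixed determinant, for all irreducible totally odd $G$-valued representations over all totally real fields: their deformation rings are flat complete intersections of the expected dimension. We make no assumption of automorphy or big image, and none at the places above $p$. The proof extracts an analogue of the Hitchin map from the growth of Sen operators near the special fibre, and shows that it does not degenerate on global deformation spaces.
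\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A number field $F$ has at most $[F:\QQ]$ independent $\ZZ_p$-extensions. Indeed, the class number is finite, so a family of $p$-adic characters is determined up to finite ambiguity by its values on the local units above $p$. It is natural to ask what becomes of this bound for representations into a reductive group. Obstruction theory bounds the dimension of a deformation ring from below, and Mazur's dimension conjecture \cite{Maz}, \cite[Lecture 4]{Gou} predicts that the lower bound is attained for irreducible representations. We prove an upper bound for every number field and every reductive group. For totally odd representations the two bounds agree.

\subsection{Results}
Throughout, $p$ is odd. Let $\OO$ be the ring of integers of a finite extension of $\Qp$, with uniformiser $\varpi$ and residue field $k$. Let $G$ be a generalised reductive group over $\OO$, that is, a smooth affine group scheme with $G^0$ reductive and $G/G^0$ finite. Write $b_G$ for the dimension of a Borel subgroup of a geometric fibre of $G^0$.

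Let $S$ be a finite set of places of a number field $F$, containing those above $p$ and $\infty$, and let $\Gamma=\Gal(F_S/F)$. Let $\Thetabar$ be a continuous $k$-valued $G$-pseudocharacter of $\Gamma$. Pa\v{s}k\=unas and Quast \cite{PQ1} proved that its deformation ring $R^{\ps}_{\Thetabar}$ is noetherian. For $v\mid p$ let $R^{\ps}_v$ be the deformation ring of its restriction to a decomposition group at $v$.

\begin{thm}\label{main}
After enlarging $\OO$, there are $c=[F:\QQ]\,b_G$ elements $a_1,\dots,a_c$, each in the maximal ideal of some $R^{\ps}_v$ with $v\mid p$, such that $R^{\ps}_{\Thetabar}$ is finite over $\OO\br{a_1,\dots,a_c}$. In particular,
\[
\dim R^{\ps}_{\Thetabar}/\varpi\le [F:\QQ]\,b_G .
\]
\end{thm}

The bound depends neither on $S$ nor on $\Thetabar$. The rigid analytic space $X_G$ of $G$-pseudocharacters of $\Gamma$ is the disjoint union of the generic fibres of these rings \cite[Theorem 1.6]{PQ1}. Hence we obtain:

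\begin{cor}
Every irreducible component of $X_G$ has dimension at most $[F:\QQ]\,b_G$.
\end{cor}

Let $G_1$ be a connected reductive normal subgroup scheme of $G$ containing the derived group of $G^0$. Let $A$ be $\OO$ or $\OO[1/p]$, with residue field $\kappa$. Let $\rho:\Gamma\to G(\kappa)$ be continuous, and let $\psi:\Gamma\to (G/G_1)(A)$ be a continuous lift of $\rho$ modulo $G_1$. Let $R^{\square,\psi}_\rho$ be the $A$-algebra classifying the lifts of $\rho$ which induce $\psi$. We call $\rho$ \emph{irreducible} if its image normalises no proper parabolic subgroup of $G^0_{\bar\kappa}$. We call it \emph{totally odd} if $F$ is totally real and the $(-1)$-eigenspace of every complex conjugation on $\Lie G_1$ has dimension $b_{G_1}$.

\begin{thm}\label{mazur}
If $\rho$ is irreducible and totally odd, then $R^{\square,\psi}_\rho$ is a complete intersection, flat over $A$ of relative dimension $\dim G_1+[F:\QQ]\,b_{G_1}$.
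\end{thm}

In particular, such a mod $p$ representation lifts to characteristic zero without enlarging $S$. The theorem covers $\GL_2$ with totally odd determinant, $\GSp_{2g}$ with totally odd multiplier, odd polarised representations of CM fields, and the exceptional groups. When $A=\OO[1/p]$, the reduction of $\rho$ is arbitrary.

\subsection{What was known before}
Over $p$-adic fields the dimension conjecture was proved by B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP} for $\GL_n$ and by Pa\v{s}k\=unas--Quast \cite{PQ2} for all $G$. There local duality controls $H^2$. Over a number field $H^2$ involves class groups, and no such control is available.

For odd two-dimensional representations over $\QQ$, B\"ockle \cite{Boe} proved the conjecture under Taylor--Wiles and local hypotheses. Zhang \cite{Zha} removed these hypotheses for odd $p$, and treated reducible pseudocharacters as well, using the $p$-adic Langlands correspondence for $\GL_2(\Qp)$. Allen \cite{All} treated polarised representations which are automorphic, have adequate image and satisfy conditions at $p$. Finiteness of global rings over local ones was proved under hypotheses of this kind by Allen--Calegari \cite{AlC}, and for $\GL_2$ over $\QQ$ in \cite{Zha}.

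The strategy of \cite{Boe} and \cite{All} is to find a smooth automorphic point on each irreducible component. For general $F$ and $G$ we have no such points. One can hope for automorphy over an extension of $F$ and after embedding $G$ into a larger group, but the dimension of the resulting Hecke algebra is far larger than the bound in Theorem \ref{main}.

\subsection{What we do}
We look for a property of Hecke algebras which is insensitive to enlarging the field and the group. Let $y$ be a characteristic $p$ point of a local deformation space, and let $f$ be an invariant polynomial of degree $j$ on $\Lie G$. Choose points of characteristic zero congruent to $y^{1/p^m}$, with Sen operators $\theta_m$. We show in Section \ref{sec_sen} that $p^{mj}f(\theta_m)$ converges. The reason is that Frobenius agrees modulo $p$ with an Adams operation, which multiplies Sen weights by $p$.

The limits behave like sections of $\OO(j)$ on the Fargues--Fontaine curve, so together they resemble a Hitchin map. Each coordinate of degree $j$ can be made arbitrarily small by imposing $j$ equations. The degrees of the fundamental invariants add up to $b_G$, so $[F:\QQ]\,b_G$ equations make the whole map small.

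It remains to show that the map cannot be small along a global curve. In Section \ref{sec_iw} we prove this for Hecke algebras of definite unitary groups. The Sen operator determines the infinitesimal character, as discovered by Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS1}, and this bounds a Gelfand--Kirillov dimension. The use of symbols of Casimir operators for such bounds goes back to \cite{DPS2} and to Sorgdrager \cite{Sor}, who obtained the sharp bound for $\GL_2$. In higher rank we adapt Laumon's isotropy argument for the global nilpotent cone \cite{Lau}.

Finally, we show in Section \ref{sec_aut} that after a base change a whole polarised deformation space modulo $p$ lies in the spectrum of such a Hecke algebra. The base change, constructed in Section \ref{sec_h2}, makes $H^2$ small compared with the degree of the field. Any two components then meet in a curve with Zariski dense monodromy, and we patch at that curve in the manner of Skinner--Wiles \cite{SW1} and Pan \cite{Pan}.

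\subsection{What remains open}
We do not treat $p=2$. If $\rho$ is not totally odd, Theorem \ref{main} does not reach the conjectured dimension. Already for $G=\GL_1$, closing this gap is Leopoldt's conjecture.

\section{Pseudocharacters and their points}

We write $G_K$ for the absolute Galois group of a field $K$. If $L$ is a number field, $G_{L,p}$ is the Galois group of its maximal extension unramified outside $p\infty$. We enlarge $\OO$ whenever convenient, and assume that $G^0$ is split and $G/G^0$ is constant.

A pseudocharacter over an algebraically closed field comes from a $G$-semisimple representation, unique up to $G^0$-conjugacy \cite[Theorems 3.7, 3.8]{Qua}. We identify $\GL_n$-pseudocharacters with Chenevier's determinants \cite{EM}. A determinant is determined by the characteristic polynomials of group elements, and is defined over any ring containing their coefficients \cite[\S1]{Che}. If it is residually trivial then it factors through the maximal pro-$p$ quotient \cite[Theorem 1.1]{PQ1}.

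\begin{lem}\label{finite}
Let $\qq\ni\varpi$ be a prime of $R^{\ps}_{\Thetabar}$ and let $\rho_\qq$ be the associated $G$-semisimple representation. If an open subgroup of $\Gamma$ has unipotent image under $\rho_\qq$, then $\qq$ is maximal.
\end{lem}
\begin{proof}
We may assume that the subgroup is normal and maps to $G^0$. Its image is $G$-completely reducible \cite[Theorem 3.10, \S6]{BMR} and unipotent, hence trivial. A finite group has only finitely many conjugacy classes of $G$-semisimple representations \cite{Mar}, so $\rho_\qq$ is conjugate to a representation over $\bar k$. Thus the universal pseudocharacter is constant modulo $\qq$, and $R^{\ps}_{\Thetabar}/\qq=k$.
\end{proof}

\begin{lem}\label{framed}
Let $\bar\rho:\Gamma\to G(k)$ be $G$-semisimple with pseudocharacter $\Thetabar$. Above every prime $\qq$ of $R^{\ps}_{\Thetabar}$ there is a prime $\mathfrak Q$ of the framed deformation ring $R^\square_{\bar\rho}$ with $\dim R^\square_{\bar\rho}/\mathfrak Q\ge\dim R^{\ps}_{\Thetabar}/\qq$.
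\end{lem}
\begin{proof}
The scheme $X^{\mathrm{gen}}$ of representations is of finite type over $R^{\ps}_{\Thetabar}$, and its GIT quotient maps homeomorphically onto $\Spec R^{\ps}_{\Thetabar}$ \cite[Corollaries 1.4, 1.5]{PQ1}. Let $Z$ be the closure of an irreducible component of the fibre over $\qq$. It is $G^0$-stable, so its image is closed \cite{Ses}. Hence it contains the unique closed orbit in the closed fibre, which is the orbit of $\bar\rho$. The dimension formula gives $\dim\OO_{Z,\bar\rho}\ge\dim R^{\ps}_{\Thetabar}/\qq$. Since $R^\square_{\bar\rho}$ is the completed local ring of $X^{\mathrm{gen}}$ at $\bar\rho$ \cite{PQ2}, a component of maximal dimension of $\widehat\OO_{Z,\bar\rho}$ gives $\mathfrak Q$.
\end{proof}

Let $v$ be the valuation on $\Cp$ with $v(p)=1$, and put $|x|=p^{-v(x)}$. On the tilt $\Cf$ put $v(x)=v(x^\sharp)$. Congruence modulo $p^\delta$ means congruence modulo $\{v\ge\delta\}$. For $0<\delta\le1$ the map $\sharp$ identifies $\OO_{\Cf}$ and $\OO_{\Cp}$ modulo $p^\delta$, so we may compare elements of the two rings.

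A \emph{CNL ring} is a complete noetherian local ring $Y$ with finite residue field of characteristic $p$. A \emph{point of characteristic $0$} of $Y$ is a continuous homomorphism to the integers of a finite extension of $\Qp$ in $\Cp$. A \emph{point of characteristic $p$} is a continuous homomorphism $y:Y\to\OO_{\Cf}$. Points need not be $\OO$-linear, so composing $y$ with powers of Frobenius gives points $y^{p^m}$ for $m\in\ZZ$. We put
\[ r(y)=\min\{v(y(a)):a\in\mm_Y\}. \]
An \emph{arc} is a local homomorphism $Y\to k'\br t$, with $k'$ finite, which does not kill $\mm_Y$. A point lies on the arc if it factors through it.

\begin{lem}\label{lift}
Let $Y$ be a CNL domain. There is an $N\ge1$ such that, for $0<\delta\le1$, every continuous homomorphism $Y\to\OO_{\Cp}/p^\delta$ is congruent modulo $p^{\delta/N}$ to a point of the same characteristic as $Y$.
\end{lem}
\begin{proof}
The ring $Y$ is finite, of degree $N$ say, over a power series ring $Y_0$ over $\ZZ_p$ or $\Fp$. Let $f_i$ be module generators. The characteristic polynomial of $\sum Z_if_i$, with $Z_i$ indeterminates, has coefficients in $Y_0[Z]$. It splits into the linear factors given by the conjugates of the $f_i$. Lift the homomorphism on $Y_0$ to a point, and extend this point to a finite extension of $Y_0$ containing the conjugates. We obtain points $y_1,\dots,y_N$ of $Y$. If $c_i$ lifts the given image of $f_i$, then by Cayley--Hamilton
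\[ \prod_{l=1}^N\sum_i Z_i\,(c_i-y_l(f_i))\equiv0 \pmod{p^\delta}. \]
By Gauss's lemma one factor vanishes modulo $p^{\delta/N}$.
\end{proof}

\section{Sen operators near the special fibre}\label{sec_sen}

Let $K$ be a finite extension of $\Qp$. For a continuous representation $\rho$ of $G_K$ over a finite extension of $\Qp$ in $\Cp$, with Sen operator $\theta_\rho$ \cite{Sen}, put
\[ \sigma_j(\rho)=\tr\theta_\rho^{\,j}\in\Cp\otimes_{\Qp}K\qquad(j\ge1). \]
This depends only on the determinant law of $\rho$, and does not change when $K$ is enlarged. Tensor products carry the tensor product norm. The letter $C$ denotes constants, which may change from line to line.

\subsection{A series for the Sen polynomial}
Let $K_m=K(\mu_{p^m})$ and $K_\infty=\bigcup K_m$. We replace $K$ by $K_a$ for a large $a$, so that $K_\infty/K$ is a totally ramified $\ZZ_p$-extension. Let $\gamma$ be a topological generator of its Galois group. The next lemma is a form of an estimate of Cherbonnier--Colmez \cite{CC}.

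\begin{lem}\label{decomp}
If $a$ is large, there is a $c$ with the following property. For all large $m$, every $x\in\widehat K_\infty$ equals $y+(\gamma-1)z$ with $y\in K_m$, $z\in\widehat K_\infty$ and $v(y),v(z)\ge v(x)-cp^{-m}$.
\end{lem}
\begin{proof}
The field of norms $\mathbf E\subset\Cf$ is finite separable over $\Fp(\!(\varepsilon-1)\!)$, where $\varepsilon=(1,\zeta_p,\dots)$. The number $b=v(\gamma\varepsilon-\varepsilon)$ tends to infinity with $a$. There is a $c_1$ independent of $a$ with $v(\gamma f-f)\ge v(f)+b-c_1$ on $\mathbf E$: this is clear on $\Fp(\!(\varepsilon-1)\!)$, and Hensel's lemma gives it for a primitive element. So for large $a$ we have $v(\gamma f-f)\ge v(f)+b+1$ on $\mathbf E^p$. For $0<i<p$ and $f\in\mathbf E^p$,
\[ (\gamma-1)(\varepsilon^if)=\varepsilon^i\big((\eta-1)\gamma f+(\gamma-1)f\big),\qquad \eta=\gamma\varepsilon^i/\varepsilon^i\in\mathbf E^p, \]
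and $v(\eta-1)=b$. Thus $\gamma-1$ is bijective on $\varepsilon^i\mathbf E^p$ and raises valuations by exactly $b$. The projections of $\mathbf E=\bigoplus_{i=0}^{p-1}\varepsilon^i\mathbf E^p$ are bounded. Hence every $x\in\mathbf E$ is $y+(\gamma-1)z$ with $y\in\mathbf E^p$, with a loss of valuation at most some $c$. Taking $p$-power roots and iterating, every $x\in\mathbf E^{1/p^l}$ is $y+(\gamma-1)z$ with $y\in\mathbf E^{1/p^m}$, with loss at most $cp^{-m}$.

There is a $\delta>0$, independent of $a$, such that the integers of $K_l$ and $\mathbf E^{1/p^l}$ agree modulo $p^\delta$ for large $l$ \cite{Win}. For large $a$ we can scale $x\in\widehat K_\infty$ by $K^\times$ so that $\delta/4\le v(x)<\delta/2$. If $cp^{-m}\le\delta/4$, the previous paragraph gives the decomposition up to a remainder of valuation at least $v(x)+\delta/2$. We conclude by iteration.
\end{proof}

Let $\Pi$ be the maximal pro-$p$ quotient of $G_K$, with topological generators $g_1,\dots,g_l$. For rational $s>0$ let $\FF_s$ be the completion of the free algebra $\Qp\langle X_1,\dots,X_l\rangle$ for the Gauss valuation in which a word $u$ of length $|u|$ has valuation $s|u|$. A representation $\rho$ of $\Pi$ is \emph{$s$-small} if $X_i\mapsto\rho(g_i)-1$ extends continuously to $\FF_s$. A non-empty word is \emph{primitive} if it is not a proper power.

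\begin{prop}\label{series}
Fix $j\ge1$. There is a $C$ such that, for every small rational $s>0$, there are $a_{u,k}\in K$, indexed by primitive words $u$ up to rotation and integers $k\ge1$, with
\[ \sigma_j(\rho)=\sum_{u,k}a_{u,k}\tr\rho(u^k) \]
for all $s$-small $\rho$. The numbers $|a_{u,k}|\,p^{-sk|u|}$ tend to $0$ and are at most $Cs^{1-j}/|k|$, where $|k|$ is the $p$-adic absolute value.
\end{prop}
\begin{proof}
Let $\mathcal B$ be the quotient of $\FF_s$ by the common kernel of all $s$-small representations. Then $g_i\mapsto1+X_i$ defines a continuous homomorphism $G_K\to\mathcal B^\times$ which is congruent to $1$ modulo $p^s$. We regard it as a cocycle with values in $\mathcal B\widehat\otimes\Cp$.

Almost \'etale descent costs an arbitrarily small amount of valuation \cite[\S3.2, \S4.1]{BeCo}. So the cocycle is cohomologous to one inflated from $\Gal(K_\infty/K)$, whose value $A$ at $\gamma$ satisfies $v(A-1)\ge3s/4$. Let $m$ be minimal with $cp^{-m}\le s/8$. Lemma \ref{decomp} extends to $\mathcal B\widehat\otimes\widehat K_\infty$, since $\mathcal B$ has an orthogonal basis. Suppose that $A=A_0+x$ with $A_0\in\mathcal B\otimes K_m$, $v(A_0-1)\ge s/2$ and $v(x)\ge3s/4$. Write $x=y+(\gamma-1)z$. Then
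\[ (1+z)A(1+\gamma z)^{-1}=A_0+y+x',\qquad v(x')\ge v(x)+3s/8. \]
Starting from $A_0=1$ and iterating, we reach $A\in\mathcal B\otimes K_m$ with $v(A-1)\ge s/2$. Lift $A$ to $\FF_s\otimes K_m$, keeping this bound.

Consider $g=A\gamma$ in $\FF_s\otimes_{\Qp}\End_K(K_m)$. On $K_m$ the operator $\gamma-1$ raises valuations by at least the valuation of a uniformiser, and $p^{-m}\asymp s$. So $v(g-1)\ge s/C$, and
\[ \theta=\log g/\log\cyc(\gamma) \]
has norm at most $C/s$. Put $N=[K_m:K]$. Since $g^N$ lies in $\FF_s\otimes K_m$, so does $\theta$, and its image under an $s$-small $\rho$ is the Sen operator. Let $\Tr$ be the trace on $\End_K(K_m)$, and put $\Phi=N^{-1}\Tr\theta^j\in\FF_s\otimes K$. Then $\tr\rho(\Phi)=\sigma_j(\rho)$. Modulo the closed span of commutators we may write $\Phi=\sum a_{u,k}u^k$. The trivial representation shows that there is no constant term.

Adjoin variables $X_i'$ of valuation $s$, and let $\partial$ be the derivation $X_i\mapsto X_i'$. It has norm at most $1$. Modulo commutators,
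\[ \partial\Phi=\frac{j}{\log\cyc(\gamma)}\,N^{-1}\Tr\big(\partial A\,A^{-1}\theta^{j-1}\big). \]
The argument of $\Tr$ has coefficients in $K_m$. There $N^{-1}\Tr$ is Tate's normalised trace, which is bounded independently of $m$ \cite[\S3.1]{Tat}. Hence $|\partial\Phi|\le Cs^{1-j}$. On the other hand $\partial(u^k)$ is $k$ times a sum of $|u|$ distinct cyclic words, and different pairs $(u,k)$ give different words. The bound follows.
\end{proof}

Consider continuous $n$-dimensional determinants $D$ of $\Pi$, with values in the integers of a finite extension of $\Qp$ or in $\OO_{\Cf}$. We say that $D$ has \emph{depth $r$} if it is congruent to the trivial determinant modulo $p^r$. The coefficients of the characteristic polynomials of words in $l$ generic matrices generate a finitely generated ring \cite{Don,Ses}. Choose generators among these coefficients, of degree at most $N_0$, and put $s=r/(2N_0)$.

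If $D$ has depth $r$, then the eigenvalues of a word $u$ in the $g_i-1$ have valuation at least $2s|u|$. In characteristic $0$ the semisimple representation attached to $D$ is therefore $s$-small, because the trace form on the algebra it generates is non-degenerate. In characteristic $p$ we interpret $\tr(u^k)$ as $\sum(\lambda^\sharp)^k$, the sum over the eigenvalues $\lambda$ of $u$. In both cases the series of Proposition \ref{series} converges, uniformly in $D$. We call its sum $\Phi_r(D)$. In characteristic $0$ it equals $\sigma_j(D)$. In particular, for a determinant over a reduced CNL ring, $\sigma_j$ is an analytic function on the rigid generic fibre.

\begin{cor}\label{compare}
Let $r>0$ be small and rational, and let $r\le\delta\le1$. If $D$ and $D'$ have depth $r$ and are congruent modulo $p^\delta$, then
\[ |\Phi_r(D)-\Phi_r(D')|\le Cr^{1-j}/\delta, \]
where $C$ depends only on $K$, $n$ and $j$.
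\end{cor}
\begin{proof}
Choose $\alpha\in\Cf$ with $v(\alpha)=s$. For a word $u$ put $P=\prod(1-\lambda T)$, where $\lambda$ runs over the eigenvalues of $u$ under $D$, or their images under $\sharp$, divided by $(\alpha^\sharp)^{|u|}$. Define $P'$ likewise. After this rescaling the chosen generators take integral values, which for $D$ and $D'$ are congruent modulo $p^{\delta-N_0s}$. So $P\equiv P'$ modulo $p^{\delta/2}$, and the coefficients of $\log(P'/P)$ have norm at most $C/\delta$. The coefficient of $T^k$ is $k^{-1}(\sum\lambda^k-\sum\lambda'^k)$. The assertion follows from the bound in Proposition \ref{series}.
\end{proof}

\subsection{Hitchin functions}
Let $Y$ be a CNL ring. A \emph{Teichm\"uller polynomial} is a function on the characteristic $p$ points of $Y$ of the form $y\mapsto\sum_{k\in\ZZ}p^k\,y(x_k)^\sharp$. Here the sum is finite and the $x_k$ lie in the maximal ideal of the perfection of $Y/p$. A $\Cp$-valued function $h$ has \emph{weight $j$} if $h(y^p)=p^jh(y)$ and, for every $r>0$, it is a uniform limit of Teichm\"uller polynomials on $\{r(y)\ge r\}$. Evaluation of Witt vectors is a ring homomorphism, so the functions of weight $j$ form a $\Qp$-vector space.

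\begin{prop}\label{hitchin}
Let $K$ be any finite extension of $\Qp$. Suppose that no minimal prime of $Y$ contains $p$, and let $D$ be a continuous determinant of $G_K$ over $Y$. Let $y$ be a point of characteristic $p$.
\begin{enumerate}
\item Let $\rho_m$ be characteristic $0$ representations of a fixed open subgroup of $G_K$, whose determinants are congruent to $D$ at $y^{1/p^m}$ modulo a fixed $p^\delta$. Such sequences exist, and
\[ h_j(D,y)=\lim_{m\to\infty}p^{mj}\sigma_j(\rho_m)\in\Cp\otimes_{\Qp} K \]
exists and does not depend on the sequence.
\item Let $0<r\le\delta\le1$ and $r\le r(y)$. If a point $y'$ of characteristic $0$ is congruent to $y$ modulo $p^\delta$, then $|\sigma_j(y')-h_j(D,y)|\le Cr^{1-j}/\delta$, where $C$ depends only on $Y$, $D$ and $j$.
\item The coordinates of $h_j(D,\cdot)$ in a $\Qp$-basis of $K$ have weight $j$.
\end{enumerate}
\end{prop}
\begin{proof}
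By Lemma \ref{lift} there is an $N$, depending only on $Y$, such that we may take for $\rho_m$ a point of $Y$ congruent to $y^{1/p^m}$ modulo $p^{1/N}$. For the estimates we enlarge $K$ so that the residual determinant is trivial and Corollary \ref{compare} applies. Let $r\le\min(1,r(y))$.

There are representations $S^\pm$ of $\GL_n$ over $\ZZ$, sums of tensor products of exterior powers, whose difference has character $\sum x_i^p$. Thus
\[ \sigma_j(S^+\rho)-\sigma_j(S^-\rho)=p^j\sigma_j(\rho). \]
Modulo $p^{1/N}$ the characteristic polynomials of $\rho_m$ are the Frobenius twists of those of $\rho_{m+1}$. So the determinants of $\rho_m\oplus S^-\rho_{m+1}$ and $S^+\rho_{m+1}$ are congruent modulo $p^{1/N}$. They have depth $r/(Np^{m+1})$, and Corollary \ref{compare} gives
\begin{equation}\label{cauchy}
|p^{mj}\sigma_j(\rho_m)-p^{(m+1)j}\sigma_j(\rho_{m+1})|\le Cp^{-m}r^{1-j}.
\end{equation}
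Hence the limit exists. By the same corollary, another sequence changes the $m$-th term by $O(p^{-m})$. This proves (1). Part (2) follows from \eqref{cauchy} on comparing $y'$ with $\rho_0$.

The equation $h_j(D,y^p)=p^jh_j(D,y)$ follows from (1). By \eqref{cauchy} and Corollary \ref{compare}, on $\{r(y)\ge r\}$ the function $h_j$ is the uniform limit of $p^{mj}\Phi_{r/p^m}$ evaluated at $y^{1/p^m}$. The Witt vector $\sum[\lambda^k]$, summed over the eigenvalues of a word, has coordinates which are integral polynomials without constant term in the coefficients of the characteristic polynomial. So each term of the series is a uniform limit of Teichm\"uller polynomials. This proves (3).
\end{proof}

\begin{lem}\label{digits}
Let $h$ have weight $j$ and let $\epsilon>0$. There are $a_1,\dots,a_j\in\mm_Y$ such that $|h(y)|\le(\epsilon/r(y))^j$ for every point $y$ on an arc which kills $a_1,\dots,a_j$.
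\end{lem}
\begin{proof}
Choose a Teichm\"uller polynomial $x=\sum p^k\,y(x_k)^\sharp$ with $v(h-x)\ge3j$ on $\{r(y)\ge\epsilon/p^2\}$. Let $a_1,\dots,a_j$ lift suitable $p^m$-th powers of $x_0,\dots,x_{j-1}$. On an arc killing them we have $v(y(x_k))=r(y)\nu_k$ with constants $\nu_k\in(0,\infty]$, and $\nu_k=\infty$ for $0\le k<j$. The function $N(u)=\min_k(k+u\nu_k)$ is concave and increasing. We have $v(x(y))\ge N(r(y))$, with equality for all but finitely many values of $r(y)$. These values are dense in $\mathbb R_{>0}$, so the equation $h(y^p)=p^jh(y)$ gives
\[ \min(N(pu),3j)=\min(N(u)+j,3j)\qquad(u\ge\epsilon/p^2). \]

We claim that $N\ge0$ on $[\epsilon/p,\infty)$. Otherwise $N(u)=k+u\nu_k<0$ on some open interval there, with $k<0$. Concavity gives $j=N(u)-N(u/p)\ge(1-1/p)u\nu_k$, so $u\nu_k\le2j$. Choose $m$ with $0\le k+mj<j$. Then $N(u)+mj<3j$, so $N(p^mu)=k+mj+u\nu_k$ on the interval. Thus a linear piece of $N$ has constant term $k+mj$, which contradicts $\nu_{k+mj}=\infty$.

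So $|h(y)|\le1$ whenever $r(y)\ge\epsilon/p$. For general $y$, apply this to the point $y^{p^m}$ with $\epsilon/p\le p^mr(y)<\epsilon$.
\end{proof}

\begin{thm}\label{local}
Let $Y$ be the deformation ring of a continuous $k$-valued $G$-pseudocharacter of $G_K$, with universal deformation $\Theta$. Let $\tau$ be a representation of $G$, let $J\ge1$ and let $\epsilon>0$. There are $[K:\Qp]\,b_G$ elements of $\mm_Y$ such that
\[ |h_j(\tau\circ\Theta,y)|\le(\epsilon/r(y))^j\qquad(1\le j\le J) \]
for every point $y$ on an arc which kills them.
\end{thm}
\begin{proof}
No minimal prime of $Y$ contains $p$, since $Y$ is equidimensional and $\dim Y/\varpi=\dim Y-1$ \cite[Theorem 1.5]{PQ2}. Let $K'/K$ be cut out by the map $G_K\to G/G^0$, and let $\Delta=\Gal(K'/K)$. Let $I$ be the ring of Weyl invariants in the symmetric algebra of the rational character group of a maximal torus of $G^0$. The group $\Delta$ acts on $I$. Choose a $\Delta$-stable graded subspace $\bigoplus_j P_j$ which freely generates $I$. Then $\sum j\dim P_j=b_G$. The degree $j$ part of $I$ is spanned by the sums $\mathrm{ch}_j(V)$ of the $j$-th powers of the weights of representations $V$ of $G^0$.

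The Sen operator of a representation $\rho:G_K\to G(\overline\QQ_p)$ lies in $\Lie G\otimes_{\Qp}\Cp$. Evaluating invariants on it gives a $\Delta$-equivariant ring homomorphism $I\to\Cp\otimes K'$, which sends $\mathrm{ch}_j(V)$ to $\sigma_j(V\circ\rho|_{G_{K'}})$. Passing to the limit in Proposition \ref{hitchin}, we obtain for every $y$ an equivariant ring homomorphism $H_y:I\to\Cp\otimes K'$ with $H_y(\mathrm{ch}_j(V))=h_j(V\circ\Theta|_{G_{K'}},y)$.

The restriction of $H_y$ to $P_j$ lies in $\Cp\otimes_{\Qp}\Hom_\Delta(P_j,K')$. By the normal basis theorem it has $[K:\Qp]\dim P_j$ coordinates, and each has weight $j$. Every $h_j(\tau\circ\Theta,y)$ is a fixed weighted homogeneous polynomial of weight $j$ in all these coordinates. Apply Lemma \ref{digits} to each coordinate, with a smaller $\epsilon$.
\end{proof}

\section{Iwasawa modules}\label{sec_iw}

Let $(K_v)$ be a finite family of finite extensions of $\Qp$, of total degree $d$, all split by $\OO[1/p]$. Put
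\[ \beta=d\,n(n+1)/2. \]
Let $U$ be a uniform open subgroup of $\prod_v\GL_n(K_v)$ and let $\Lambda=\OO\br U$. This ring is Auslander regular \cite{Ven}. The dimension of a finitely generated $\Lambda$-module is $1+dn^2$ minus its grade. It does not change when $U$ is shrunk.

Let $M\ne0$ be a finite free $\Lambda$-module. Let $T$ be a CNL $\OO$-algebra with residue field $k$, acting faithfully and continuously on $M$ by $\Lambda$-linear maps. Let $D_v$ be continuous $n$-dimensional determinants of $G_{K_v}$ over $T$. We assume:
\begin{itemize}
\item[$(*)$] For every irreducible algebraic representation $V$ of $\prod_v\mathrm{Res}_{K_v/\Qp}\GL_n$, the $T[1/p]$-module $V\otimes_\Lambda M$ is semisimple. At every point of its support, the Sen weights of the $D_v$ are the entries of the infinitesimal character of $V$, up to a sign and a shift which do not depend on $V$.
\end{itemize}
Polynomials are dense in the continuous functions on $U$, so $(*)$ implies that $T$ is reduced. We call a prime $\pp\ni\varpi$ of $T$ \emph{$\epsilon$-degenerate} if
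\[ |h_j(D_v,y)|\le(\epsilon/r(y))^j \]
for all $v$, all $j\le n$ and all characteristic $p$ points $y$ of $T/\pp$. The maximal ideal is $\epsilon$-degenerate for every $\epsilon>0$.

For a matrix $x$ let $o(x)$ be the dimension of its conjugacy class.

\begin{lem}\label{pencil}
Let $\Bbbk$ be a finitely generated extension of $\bar k$. Let $x,a\in M_n(\Bbbk)$ be such that $x+ta$ is nilpotent, where $t$ is an indeterminate. Then
\[ \dim_\Bbbk\{\partial x:\partial\in\mathrm{Der}_{\bar k}(\Bbbk),\ \partial a=0\}\le\tfrac12\big(o(x)-o(a)+n(n-1)\big). \]
\end{lem}
\begin{proof}
For a nilpotent $z\in M_n(\Bbbk)$ choose $g$ with $g^{-1}zg$ strictly upper triangular, and put $\lambda(z)=\tr(z\,dg\,g^{-1})\in\Omega_{\Bbbk/\bar k}$. This expression is unchanged when $g$ is multiplied on the right by an upper triangular matrix or by a constant matrix. By the Bruhat decomposition it does not depend on $g$.

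Choose $g$ so that $g^{-1}zg$ is a constant Jordan matrix. Then $\partial z=[\xi,z]$ with $\xi=\partial g\,g^{-1}$, and $d\lambda(z)(\partial,\partial')=-\tr(z[\xi,\xi'])$. So $d\lambda(z)$ is pulled back from a symplectic form $\omega_z$ on $[M_n,z]$.

Now form $\lambda(x+ta)$ over $\Bbbk(t)$, with $dt=0$. At each closed point of $\mathbb P^1_\Bbbk$ the Iwasawa decomposition lets us choose $g$ regular and invertible. Hence $\lambda(x+ta)$ is a polynomial of degree at most one in $t$, compatible with specialisation at $t=0,1,\infty$. Therefore
\[ \lambda(x+a)=\lambda(x)+\lambda(a). \]
It follows that the space of triples $(\partial x,\partial a,\partial(x+a))$ is isotropic for $\omega_x\oplus\omega_a\oplus(-\omega_{x+a})$. Its dimension is at most $\frac12(o(x)+o(a)+n(n-1))$.

Adjoining a generic matrix to $\Bbbk$ and conjugating $x$ and $a$ by it does not decrease the left hand side of the lemma. After doing so, the projection from the triples to $[M_n,a]$ is surjective. Its kernel has the required dimension.
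\end{proof}

\begin{prop}\label{GK}
There is an $\epsilon>0$ such that $\dim M/\pp M\le d\,n(n-1)/2$ for every $\epsilon$-degenerate prime $\pp$.
\end{prop}
\begin{proof}
\emph{Step 1: coordinates.} Fix $v$. Let $\pi$ be a uniformiser of $K_v$ and $e$ the ramification index. Take the $\Qp$-basis of $M_n(K_v)$ consisting of the matrices
\[ e_i=\pi^{-m_0-m(i)}\omega E_{ab},\qquad 0\le m(i)<e, \]
where $\omega$ runs over lifts of a basis of the residue field and $m_0$ is large. Let $(Y_i)$ be the dual basis for the trace form, and put $g_i=\exp Y_i$ and $b_i=g_i-1$. We may assume that the $g_i$, for all $v$ together, form an ordered basis of $U$, and that $[U,U]\subset U^{p^2}$.

Choose a strictly convex increasing sequence of rationals $(w_m)_{m\ge0}$ with $w_0=1$ and $w_{m+e}=pw_m$, by perturbing $p^{m/e}$. Give $b_i$ the weight $w_{m(i)}\in[1,p)$.

Fix a $\Lambda$-basis of $M$ and generators $x_i$ of $\mm_T$. Choose $a$ with $x_i^aM\subset\mm_\Lambda M$ for all $i$, and a rational $\alpha$ with $0<a\alpha<1$. All this is independent of $\pp$. Let $t_i$ generate $\pp$, and put $\widetilde\Lambda=\Lambda\br{x,t}$. Give the $x_i$ weight $\alpha$, and the $t_i$ a large rational weight $W$ to be chosen below. The basis of $M$ gives a presentation $M=\widetilde\Lambda^l/\mathcal N$.

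\emph{Step 2: graded modules.} We use norms as in \cite{ST,AW}. For small rational $s>0$ let $v_s$ be the Gauss valuation on ordered expansions in which each variable has $s$ times its weight. Since $[U,U]\subset U^{p^2}$,
\[ v_s(b_ib_{i'}-b_{i'}b_i)\ge\min(1,sp^2)>2sp>v_s(b_i)+v_s(b_{i'}). \]
By reordering monomials we see that $v_s$ is multiplicative and that the graded ring is a commutative polynomial ring. The same holds for the weight filtration on $\widetilde\Lambda/\varpi$. Write $B_i$ for the symbol of $b_i$. Let $\mathcal D_s$ be the completion of $\widetilde\Lambda[1/p]$, and let $M_s$ be the quotient of $\mathcal D_s^l$ by the closure of $\mathcal N[1/p]$. We claim that for small $s$
\begin{equation}\label{graded}
\gr M_s=\gr(M/\varpi)[\varpi^{\pm1}].
\end{equation}
Choose finitely many $f_i\in\mathcal N$ whose reductions $\bar f_i$ have symbols generating the graded module of $\mathcal N/\varpi$. For small $s$ the symbol of $f_i$ is that of $\bar f_i$. Any $f\in\mathcal N$ can then be written as $\sum c_if_i+\varpi f'$ with $v_s(c_if_i)\ge v_s(f)$. Here $f'\in\mathcal N$, because $M$ has no $\varpi$-torsion. Iterating shows that the symbols of the $f_i$ generate $\gr\mathcal N$, which gives \eqref{graded}.

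The symbols of the $x_i^a$ kill $\gr(M/\varpi)$, since $a\alpha<1$. Those of the $t_i$ kill its quotient $\gr(M/\pp M)$. So this quotient is finite over $k[B]$, and its support $Z\subset\Spec\bar k[B]$ has dimension $\dim M/\pp M$.

\emph{Step 3: Casimir operators.} Let $\iota:K_v\to\OO[1/p]$ be an embedding and put
\[ \Xi=\sum_i\iota(e_i)\log g_i\in M_n(\mathcal D_s). \]
Let $\chi_j$ denote the $j$-th coefficient of a characteristic polynomial. Let $c_j$ be the $j$-th coefficient of the $\iota$-part of the Sen polynomial of $D_v$. Lift it to an analytic function on the open unit polydisc with coordinates $x,t$. By $(*)$ and the Harish-Chandra isomorphism, there is a central element $z_j$ of the enveloping algebra which acts as $c_j$ on every $V\otimes_\Lambda M$. Up to terms of order less than $j$ it equals $\pm\chi_j(\Xi)$.

Let $\mathcal D(U)$ be the algebra of locally analytic distributions. Then $z_j-c_j$ is a linear endomorphism of the free module $\mathcal D(U)\otimes_\Lambda M$. Its matrix entries vanish on polynomial functions, which are dense in the locally analytic functions. So it is zero. The natural map to $M_s$ is continuous and its image generates $M_s$. Hence $z_j=c_j$ on $M_s$. This is the argument of \cite{DPS1}.

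The dominant terms of $\Xi$ are among the $\iota(e_i)p^{-q}b_i^{p^q}$. Such a term has valuation $sw_m-(m_0+m)/e$, where $m=m(i)+qe$. Up to a power of $\varpi$, the terms with a given $m$ have a symbol $y_{m,\iota}\in M_n(k[B])$. Choose one $\iota$ above each embedding of the residue field of $K_v$. Then:
\begin{enumerate}
\item[(a)] The entries of the $y_{m,\iota}$ with $0\le m<e$, for all $v$ and $\iota$, are linear coordinates on $\Spec k[B]$.
\item[(b)] Up to a non-zero constant, $y_{m+e,\iota}$ is obtained from $y_{m,\iota'}$ by raising the entries to the $p$-th power. Here $\iota\mapsto\iota'$ is the permutation given by $\bar\iota=\bar\iota'^{\,p}$.
\end{enumerate}
By strict convexity, for each $m$ there is an $s$ at which exactly the terms of index $m$ and $m+1$ dominate, and $s\to0$ as $m\to\infty$. At these values $|\Xi|\asymp1/s$, with constants independent of $\pp$ and $W$. The lower order terms of $z_j$ have norm $O(s^{1-j})$.

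\emph{Step 4: degeneracy.} Let $y'$ be a characteristic $0$ point of $T$ with $v(x_i)\ge s\alpha$ and $v(t_i)\ge sW$, where $sW\le1$. By Lemma \ref{lift} it is congruent modulo $p^{sW/N}$ to a point $y$ of $T/\pp$, where $N$ depends only on $\pp$. If $W\ge N\alpha$ then $r(y)\ge s\alpha$. Proposition \ref{hitchin}(2) gives
\[ |\sigma_j(y')|\le\max\Big(\Big(\frac{\epsilon}{s\alpha}\Big)^j,\ \frac{CN\alpha}{W}\,(s\alpha)^{-j}\Big). \]
Choose $W$ so large that the first term is the larger one for all $j\le n$. By Newton's identities $|c_j(y')|\le C'(\epsilon/s\alpha)^j$, where $C'$ depends only on $n$ and $p$.

We may therefore choose $\epsilon$, independently of $\pp$, such that the supremum of the $|c_j(y')|$ is less than $|\Xi|^j$ at the values of $s$ in Step 3. The points $y'$ are the points of an affinoid algebra which acts continuously on $M_s$. So the spectral radius of $z_j$ on $M_s$ is less than $|\Xi|^j$. Hence, for large $m$, the polynomial $\chi_j$ evaluated at the symbol of $\Xi$ acts nilpotently on $\gr M_s$.

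This symbol is the sum of $y_{m,\iota}$ and $y_{m+1,\iota}$, multiplied by different powers of $\varpi$. By \eqref{graded}, $\varpi$ is a free variable on the support. Thus the pencil $y_{m,\iota}+ty_{m+1,\iota}$ is nilpotent at every point of $Z$. By (b) this holds for all $m\ge0$.

\emph{Step 5: the count.} Let $\Bbbk$ be the function field of an irreducible component of $Z$. By (b), every derivation $\partial$ of $\Bbbk$ kills $y_{e,\iota}$. Applying Lemma \ref{pencil} for $m=e-1,\dots,0$, we see that the tuples $(\partial y_{0,\iota},\dots,\partial y_{e-1,\iota})$ form a space of dimension at most
\[ \tfrac12\big(o(y_{0,\iota})-o(y_{e,\iota})\big)+e\,n(n-1)/2. \]
Since $o(y_{e,\iota})=o(y_{0,\iota'})$, the first terms cancel in the sum over $\iota$. By (a), the space of derivations of $\Bbbk$ has dimension at most $d\,n(n-1)/2$.
\end{proof}

The deduction of flatness from such a bound follows Gee--Newton \cite{GN}.

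\begin{thm}\label{nondeg}
Assume in addition that $\dim T\le1+\beta$.
\begin{enumerate}
\item $T$ is finite over a subring $\OO\br{x_1,\dots,x_\beta}$ over which $M$ is flat.
\item $M\otimes_T\kappa(\pp)\ne0$ for every prime $\pp$ of $T$.
\item For some $\epsilon>0$, the only $\epsilon$-degenerate prime is the maximal ideal.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\epsilon$ as in Proposition \ref{GK}. Let $\pp$ be $\epsilon$-degenerate, and let $\mathbf f$ generate an ideal with radical $\pp$. By Artin--Rees, the cohomology modules of the Koszul complex $K^\bullet(\mathbf f,M)$ are subquotients of finite sums of modules $M/\pp^qM$. So they have grade at least $1+\beta$. Let $H^i$ be the first non-zero one. It embeds into the cokernel of $K^{i-1}\to K^i$, which has projective dimension at most $i$. Over an Auslander regular ring, a non-zero submodule of such a module has grade at most $i$, by the double Ext spectral sequence. Hence
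\begin{equation}\label{depth}
H^i(\mathbf f,M)=0\qquad(i\le\beta).
\end{equation}

Choose $x_1,\dots,x_\beta$ so that $T$ is finite over $T_0=\OO\br{x_1,\dots,x_\beta}$. Applying \eqref{depth} to $(\varpi,x)$ gives $\mathrm{Tor}_1^{T_0}(k,M)=0$. Since $M$ is compact, it is a product of copies of $T_0$. This proves (1).

Let $\qq\subset\pp$ be a minimal prime. As $T$ is reduced, there is an $f\ne0$ with $f\qq=0$. Some coordinate $M\to T_0$ is non-zero on $fM$, and this gives a non-zero $T_0$-linear map $M/\qq M\to T_0$. We obtain a non-zero $T$-linear map $M\to\Hom_{T_0}(T/\qq,T_0)$. Its image is a finite torsion-free $T/\qq$-module, so its fibre at $\pp$ is non-zero. This proves (2).

If $\pp$ is $\epsilon$-degenerate and not maximal, then $\dim T_\pp\le\beta$. By \eqref{depth} all local cohomology of $M_\pp$ at $\pp$ vanishes. This forces $M\otimes_T\kappa(\pp)=0$, contradicting (2).
\end{proof}

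\section{Making obstructions scarce}\label{sec_h2}

We write $h^i$ for the dimension of $H^i$. The next proposition would follow from Iwasawa's conjecture that $\mu=0$. We avoid the conjecture by twisting with tamely ramified characters, in the spirit of horizontal Iwasawa theory \cite{KN}. We use the duality and base change theorems for Galois cohomology in \cite{Nek}.

\begin{prop}\label{small}
Let $L_0$ be a number field, $V_0$ a finite $k[G_{L_0,p}]$-module and $\eta>0$. There is an abelian $p$-extension $A/\QQ$ such that $L=L_0A$ satisfies
\[ 1+h^2(G_{L,p},V_0)\le\eta\,[L:\QQ]. \]
\end{prop}

Let $\Psi:G_\QQ\to k\br t^\times$ be the tautological character of the cyclotomic $\ZZ_p$-extension, and let $\kappa=k(\!(t)\!)$. For a finite $k[G_\QQ]$-module $V$ put $W=V\otimes\kappa(\Psi)$. Let $H^i(W)$ be the cohomology of $\Gal(\QQ_S/\QQ)$, where $S$ contains $p$, $\infty$ and the ramified primes. The character $\Psi$ has infinite order on the decomposition group of every prime. So $H^i(W)$ does not depend on $S$, and Poitou--Tate duality gives
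\[ H^2(W)^*=H^1_c(W^*(1))\subset H^1(W^*(1)). \]
Put $\mu(V)=h^2(W)$. The Euler characteristic formula gives $h^1(W)\ge\mu(V)$. For a prime $\ell\equiv1\pmod p$ let $\chi_\ell:G_\QQ\to\Fp$ be a character of conductor $\ell$.

\begin{lem}\label{cup}
Let $V$ be simple and $a\ge1$. Let $x\in H^1(W)$ and $\phi\in H^2(W)^*$ be non-zero. There is a prime $\ell\notin S$ with $\ell\equiv1\pmod{p^a}$ and $\phi(\chi_\ell\cup x)\ne0$.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the subgroup acting trivially on $V$ and $\mu_{p^\infty}$. Choose $\gamma$ acting trivially on $V$ and $\mu_p$, with $\Psi(\gamma)\ne1$. It is central modulo $\mathcal H$, and acts on $W$ and $W^*(1)$ by $\Psi(\gamma)$ and $\Psi(\gamma)^{-1}$. By Sah's lemma $x$ and $\phi$ restrict to non-zero equivariant homomorphisms on $\mathcal H$. Their images span, since $W$ is simple.

Suppose that $\langle x(\sigma),\phi(\sigma)\rangle=0$ for all $\sigma\in\mathcal H$. Then
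\[ \langle x(\sigma),\phi(\sigma')\rangle+\langle x(\sigma'),\phi(\sigma)\rangle=0\qquad(\sigma,\sigma'\in\mathcal H). \]
Conjugating $\sigma$ by $\gamma$ multiplies the two terms by different scalars. So both vanish, which is absurd. Fix $\sigma$ with $\langle x(\sigma),\phi(\sigma)\rangle\ne0$.

Let $W_0=V\otimes k\br t(\Psi)$. After scaling, we may assume that the cocycles $x$ and $\phi$, and the local trivialisations of $\phi$ at $S$, are integral. Take $\ell$ with $\Frob_\ell$ close to $\sigma$. At $\ell$ the cocycle $\phi$ is trivialised by
\[ m_\ell=(\Psi(\Frob_\ell)^{-1}-1)^{-1}\phi(\Frob_\ell). \]
Thus, for the set $S\cup\{\ell\}$, the image of $\phi$ in $H^1_c(W^*(1)/W_0^*(1))$ comes from the class of $m_\ell$ in the local $H^0$ at $\ell$. The compatibility of local and global duality gives
\[ \phi(\chi_\ell\cup x)\equiv u\,\langle x(\Frob_\ell),m_\ell\rangle\pmod{k\br t},\qquad u\in\Fp^\times. \]
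The right hand side is unbounded as $\Frob_\ell$ approaches $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
We first show that for every $V$ the ratio
\[ \mu\big(V\otimes k[\Gal(A/\QQ)]\big)\big/[A:\QQ] \]
can be made arbitrarily small. The function $\mu$ is subadditive in exact sequences. So the ratio does not increase when the $p$-extension $A$ is enlarged, and we may assume that $V$ is simple. Put $\mu=\mu(V)$, and let $p^a>\mu>0$.

Consider the $\kappa$-span of the maps $\chi_\ell\cup:H^1(W)\to H^2(W)$ with $\ell\equiv1\pmod{p^a}$. Let $b$ be an element of maximal rank. Since $\kappa$ is infinite, every element of the span maps the kernel of $b$ into its image. By Lemma \ref{cup}, $b$ is injective or surjective. As $h^1\ge h^2$, it is surjective.

Let $\ell_1,\dots,\ell_q$ be the primes involved in $b$. Let $A$ be the compositum of the cyclic fields of degree $p^a$ and conductors $\ell_i$. Put
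\[ \mathcal A=\kappa[\Gal(A/\QQ)]=\kappa[u_1,\dots,u_q]/(u_1^{p^a},\dots,u_q^{p^a}). \]
The cohomology of $W\otimes\mathcal A$ is computed by a minimal complex $H^1(W)\otimes\mathcal A\to H^2(W)\otimes\mathcal A$, whose differential has linear term $\pm\sum u_i\,\chi_{\ell_i}\cup$. So some maximal minor $f$ has order exactly $\mu$. It kills the cokernel. Counting the monomials not divisible by a leading monomial of $f$ gives $\dim\mathcal A/f\le\mu p^{a(q-1)}$. Hence the ratio is at most $\mu^2/p^a$.

Let $\QQ_m$ be the layer of degree $p^m$ of the cyclotomic $\ZZ_p$-extension. Since $H^2$ is right exact, $h^2(V'\otimes k[\Gal(\QQ_m/\QQ)])=\mu(V')p^m+O(1)$ for any fixed $V'$ and $S$. Replacing $A$ by $A\QQ_m$ for large $m$, we make $h^2(V\otimes k[\Gal(A/\QQ)])/[A:\QQ]$ arbitrarily small and $[A:\QQ]$ arbitrarily large.

Take for $V$ the induction of $V_0$ to $G_\QQ$. By Shapiro's lemma the last ratio equals $h^2(\Gal(L_S/L),V_0)/[L:L_0]$, with $S$ containing all the ramified primes. Passing to $G_{L,p}$ preserves $h^0$ and the Euler characteristic and does not increase $h^1$. So it does not increase $h^2$.
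\end{proof}

\section{Potential pro-automorphy}\label{sec_aut}

\subsection{Hecke algebras}\label{sec_hecke}
Let $n$ be even. Let $L$ be totally real of even degree $d$, and let $E/L$ be a CM quadratic extension which is unramified at all finite places and split above $p$. There is a unitary group $\mathbf G$ in $n$ variables for $E/L$ which is compact at infinity and quasi-split at all finite places. At split places we identify it with $\GL_n$.

Fix a tame level which is hyperspecial outside finitely many split places, and possibly a finite order character of it at those places. The $\OO$-dual of the corresponding space of continuous functions $\mathbf G(L)\backslash\mathbf G(\mathbb A_L^\infty)\to\OO$ is finite free over $\Lambda$, for $U$ as in Section \ref{sec_iw} with $K_v=L_v$. Algebraic automorphic forms on $\mathbf G$ have conjugate self-dual Galois representations. These have the expected Hodge--Tate weights, and satisfy local-global compatibility up to semisimplification at split places away from $p$ \cite[\S6]{Th1}. By density, the completed Hecke algebra at the unramified split places is reduced and carries a determinant of $G_E$.

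Given a residual determinant $\overline D$, let $M$ and $T$ be the corresponding localisations of the module and of the Hecke algebra. If $M\ne0$ they satisfy the assumptions of Section \ref{sec_iw}, including $(*)$. We use base change and descent between $\mathbf G$ and $\GL_n$ \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Lab}, and solvable base change \cite{ArC}.

\begin{lem}\label{sc}
The points of $\Spec T$ coming from automorphic representations which are supercuspidal at all places above $p$ are Zariski dense.
\end{lem}
\begin{proof}
We recall the argument of Emerton--Pa\v{s}k\=unas \cite{EP}. There are arbitrarily small open subgroups $U'\subset U$, with smooth characters $\psi$, such that every irreducible representation containing $\psi$ is supercuspidal. Suppose that $f\ne0$ vanishes at all the points in question. Write $f=\varpi^af'$, with $f'\in\End_\Lambda(M)$ non-zero modulo $\varpi$. Then $f'$ kills the torsion-free module $\psi\otimes_{\OO\br{U'}}M$. As $\psi$ is residually trivial, $f'$ kills $(M/\varpi)_{U'}$ for all these $U'$. This is a contradiction.
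\end{proof}

Let $F_0$ be totally real and suppose that $p\nmid n$. Let $\bar r_0:G_{F_0,p}\to\GSp_n(k)$ be continuous, with multiplier $\cyc^{1-n}$ modulo $p$. We take for $\overline D$ the determinant law of its restriction to $G_E$.

\begin{prop}\label{seed}
There are a totally real extension $L_0/F_0$ and an imaginary quadratic field $E_0$ with the following property. For every abelian $p$-extension $L/L_0$, the fields $L$ and $E=E_0L$ are as above, $\zeta_p\notin E$, $\zeta_p\in L_v$ for all $v\mid p$, and $M\ne0$ for a tame level which is everywhere hyperspecial.
\end{prop}
\begin{proof}
By \cite[Theorem 3.1.2]{BLGGT}, for odd $p$ every continuous mod $p$ representation of $G_{F_0}$ into $\GSp_n$ with this multiplier becomes automorphic over a finite totally real extension $F_1$. More precisely, up to semisimplification it arises, with its multiplier, from a regular algebraic cuspidal polarised representation $\pi$ of weight $0$. There is no hypothesis on the image. After a twist of $p$-power order we may assume that $\pi$ is self-dual.

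Let $F^*/F_1$ be generated by $\zeta_p$ and the field cut out by the component group of the algebraic monodromy group of $\pi$. A solvable base change linearly disjoint from $F^*$ remains cuspidal, since a self-twist factors through the component group. Let $E_0$ be imaginary quadratic and not contained in $F^*$. Let $\Sigma$ denote the places away from $p$ lying above ramified places of $\pi$. By \cite[Lemma 4.1.2]{CHT} we may choose a totally real solvable extension $F_2/F_1$, disjoint from $E_0F^*$, with prescribed completions at finitely many places. We arrange that $F_2$ and $E_0F_2$ satisfy the conditions on $L$ and $E$. We also arrange that the places in $\Sigma$ split in $E_0F_2$, that their norms are $1$ modulo $p^n$, and that $\pi$ has Iwahori-fixed vectors there. Then $M\ne0$ over $F_2$ for Iwahori level at $\Sigma$.

We remove $\Sigma$ as in \cite{SW2,Tay}. At each place of $\Sigma$ twist the level by $n$ distinct characters of $p$-power order. This does not change $M/\varpi$. By Lemma \ref{sc} there is an automorphic representation of this type which is supercuspidal above $p$ and has residual determinant $\overline D$. At $\Sigma$ it is an irreducible principal series. It becomes unramified outside $p$ over a totally real solvable extension $L_0/F_2$, which we take split above $p$ and disjoint from $E_0F_2(\zeta_p)$. Its base change to $E_0L_0$ is cuspidal, since it has a supercuspidal component. It remains cuspidal over $E$, because $p\nmid n$ excludes self-twists of order $p$. Descent to $\mathbf G$ over $L$ finishes the proof.
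\end{proof}

From now on $L$, $E$, $M$ and $T$ are as in Proposition \ref{seed}. Let $\GG_n=(\GL_n\times\GL_1)\rtimes\ZZ/2$ be the group of \cite[\S2.1]{CHT}. By a \emph{polarised} representation we mean a homomorphism $G_L\to\GG_n$ with multiplier $\cyc^{1-n}$ for which $G_E$ is the preimage of $\GG_n^0$. It amounts to a representation of $G_E$ with a symmetric pairing realising conjugate self-duality. We write $\fg$ for $\mathfrak{gl}_n$ with the adjoint action of $G_L$. Every complex conjugation has a fixed space of dimension $n(n-1)/2$ on $\fg$.

The homomorphism $\GSp_n\times\Gal(E/L)\to\GG_n$ of \cite[\S1.1]{BLGGT} turns $\bar r_0$ into a polarised representation over $L_0$. Let $\bar r$ be its $\GG_n$-semisimplification, restricted to $G_{L,p}$. Up to conjugacy over $\bar k$, it is the only $\GG_n$-semisimple polarised representation with determinant law $\overline D$. Indeed, the restriction to $G_E$ is semisimple, and two pairings on it differ by a self-adjoint automorphism. This automorphism has a square root which is a polynomial in it.

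Let $\RR$ be the ring of conjugate self-dual deformations of $\overline D$ on $G_{E,p}$. Let $\RR^{\mathrm{pol}}$ be the ring of deformations of the $\GG_n$-pseudocharacter of $\bar r$, and $R^\square$ the ring of lifts of $\bar r$, both with multiplier $\cyc^{1-n}$. We have maps
\[ T\twoheadleftarrow\RR\to\RR^{\mathrm{pol}}\to R^\square, \]
and $\RR\to\RR^{\mathrm{pol}}$ is finite by Lemma \ref{finite}. Suppose that a polarised representation is absolutely irreducible on $G_E$. Then its deformations correspond bijectively to the conjugate self-dual deformations of its determinant law, by \cite[Theorem 2.22]{Che} and \cite[\S2.1]{CHT}.

\begin{lem}\label{dimT}
The image of $\Spec\RR^{\mathrm{pol}}$ contains $\Spec T$, and $\dim T\le1+\beta$.
\end{lem}
\begin{proof}
Let $\rho$ be the Galois representation at one of the points in Lemma \ref{sc}. It comes from a cuspidal representation of $\GL_n$ over $E$. By local-global compatibility at $p$ \cite{Car} it is irreducible on every decomposition group above $p$. It is polarised by \cite{BeCh}. So the point lies in the image of $\Spec\RR^{\mathrm{pol}}$, which is closed. This proves the first assertion.

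Since $\zeta_p\in L_v$ and $p\nmid n$, the representation $\rho$ stays irreducible over $E(\mu_{p^\infty})$. Under this hypothesis Thorne \cite{Th2}, extending work with Newton, proved that $H^1_f(L,\fg)=0$. For $v\mid p$ we have $H^2(L_v,\fg)=0$, since $\rho$ and $\rho(1)$ are irreducible and non-isomorphic on $G_{L_v}$. The Hodge--Tate weights are regular, so
\[ h^1(G_{L,p},\fg)\le\sum_{v\mid p}\dim H^1(L_v,\fg)/H^1_f(L_v,\fg)=\beta. \]
This bounds the tangent space of $T[1/p]$ at a dense set of points.
\end{proof}

Thus Theorem \ref{nondeg} applies to $T$.

\subsection{Patching along an arc}
We call a $k$-linear arc $R^\square/\varpi\to k'\br t$ \emph{generic} if the image of $G_E$ under the corresponding representation is Zariski dense in $\GL_n$.

\begin{prop}\label{patch}
Let $\xi$ be a generic arc, with kernel $\pp_\xi$ in $\RR$. If $\pp_\xi\in\Spec T$, then every prime of $\RR/\varpi$ contained in $\pp_\xi$ lies in $\Spec T$.
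\end{prop}
\begin{proof}
In this proof all rings and modules are reduced modulo $\varpi$. Let $\kappa=k'(\!(t)\!)$, which we enlarge when needed, and let $\rho:G_{L,p}\to\GG_n(\kappa)$ be the representation at $\xi$.

For a CNL $k$-algebra $A$ with a local map to $k'\br t$, let $\widehat A$ be the completion of $\kappa\otimes_kA$ at the kernel of the map to $\kappa$. It is noetherian. The map from the corresponding localisation of $A$ to $\widehat A$ is formally smooth, hence faithfully flat and regular \cite{And}. The same holds with $\kappa$ replaced by any extension field. The construction takes $k\br{x_1,\dots,x_\beta}$ to $\kappa\br{y_1,\dots,y_\beta}$, where $y_i=x_i-\xi(x_i)$. Put $\widehat M=M\otimes_T\widehat T$. By Theorem \ref{nondeg}, $\widehat T$ is finite over $\kappa\br y$, the module $\widehat M$ is flat over $\kappa\br y$, and $\widehat M/(y)\ne0$. It suffices to show that every $f\in\ker(\widehat\RR\to\widehat T)$ is nilpotent.

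\emph{Step 1: auxiliary primes.} Let $E_\infty=E(\mu_{p^\infty})$. The Zariski closure of the image of any open subgroup of $G_{E_\infty}$ contains $\mathrm{SL}_n$. The group $G_L$ acts on the scalars in $\fg$ and in $\fg(1)$ by non-trivial characters, because $\zeta_p\notin E$. So $H^0(\fg)=H^0(\fg(1))=0$, and $H^1(G_{L,p},\fg(1))$ injects into $H^1(G_{E_\infty},\fg)$.

A non-trivial first order deformation of an absolutely irreducible representation has non-constant trace. Hence, for a non-zero class $\phi\in H^1(G_{L,p},\fg(1))$, the function $\tr(\phi(\sigma)\rho(\sigma))$ is non-zero on a non-empty open subset of $G_{E_\infty}$. This subset contains a $\sigma$ for which $\rho(\sigma)$ has distinct eigenvalues. Then $\phi(\sigma)\notin(\sigma-1)\fg$. Finitely many such elements $\sigma_1,\dots,\sigma_q$ detect all classes, and we may assume that their eigenvalues lie in $\kappa$.

By Chebotarev's theorem, for each $N$ there is a set $Q=Q_N$ of $q$ places of $L$ with the following properties. They split in $E$, their norms are $1$ modulo $p^N$, each $\rho(\Frob_v)$ has distinct eigenvalues in $\kappa$, and $H^1(G_{L,p},\fg(1))$ injects into $\bigoplus_{v\in Q}H^1(L_v,\fg(1))$. Order the eigenvalues at each $v\in Q$.

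Define $\RR_Q$ like $\RR$, allowing ramification at $Q$. By \cite[Corollary 7.6]{PQ1}, $\widehat\RR_Q$ is the corresponding deformation ring of $\rho$. At $v\in Q$ the universal deformation is a sum of $n$ characters. Their restrictions to inertia make $\widehat\RR_Q$ an algebra over $\kappa[\Delta_Q]$, where $\Delta_Q$ is the maximal $p$-quotient of $\prod_{v\in Q}(k(v)^\times)^n$. Its quotient by the augmentation ideal is $\widehat\RR$.

Let $l$ be the number of places of $L$ above $p$. Framing at these places gives $R_N=\widehat\RR_Q\br z$, with $n^2l$ variables $z$. Let $B$ be the completed tensor product of the framed deformation rings of the $\bar r|_{G_{L_v}}$ for $v\mid p$. By \cite{BIP}, or \cite[Theorems 1.1--1.3]{PQ2}, each factor modulo $\varpi$ has dimension $n^2([L_v:\Qp]+1)$, and its reduced quotient is a normal domain. So $B_{\mathrm{red}}$ is normal \cite[7.5.7]{EGA}, of dimension $n^2(d+l)$. The dual Selmer group vanishes, so the Greenberg--Wiles formula, as in \cite[\S2.3]{CHT}, gives surjections
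\[ R_\infty=\widehat B\br{X_1,\dots,X_g}\twoheadrightarrow R_N,\qquad g=nq-d\,n(n-1)/2. \]
Note that $\dim R_\infty\le\beta+nq+n^2l$.

\emph{Step 2: modules.} Let $M_{0,Q}$ be the module of \S\ref{sec_hecke} with Iwahori level at $Q$. Let $M_{1,Q}$ be the one for the kernel of the map from this level to $\Delta_Q$. Then $M_{1,Q}$ is flat over $k[\Delta_Q]$, with coinvariants $M_{0,Q}$.

The Hecke operators at $v\in Q$ give $n$ commuting characters of $L_v^\times$ acting on $M_{1,Q}$ and extending the action of $\Delta_Q$. By local-global compatibility their sum is the restriction of the determinant to the Weil group; see \cite[\S2.2]{ACC}. So $M_{1,Q}\otimes_{\RR_Q}\widehat\RR_Q$ splits into summands indexed by the orderings of the Frobenius eigenvalues. Let $\widehat M_Q$ be the summand for the chosen orderings. By Hensel's lemma the Hecke characters act on it as the characters of the universal deformation. In particular, the two actions of $\Delta_Q$ agree.

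The Iwahori--Hecke algebra over $k$ at $v\in Q$ is $k[\ZZ^n\rtimes S_n]$. A vector fixed by the Iwahori subgroup and by a simple reflection $w$ is fixed by the corresponding parahoric subgroup, since $1+w$ acts on it as $2\ne0$. Dually, $M$ is the module of $S_n^Q$-coinvariants of $M_{0,Q}$. This group permutes the summands simply transitively. Hence $(\widehat M_Q)_{\Delta_Q}\cong\widehat M$.

\emph{Step 3: the limit.} Put $M_N=\widehat M_Q\otimes_{\widehat\RR_Q}R_N$. Let $\mathcal S=\kappa\br{y,s,z}$, with maximal ideal $\nn$, where the $nq$ variables $s$ generate the augmentation ideal of $\kappa[\Delta_Q]$. Lift the $y_i$ to $R_N$, and lift the resulting map $\mathcal S\to R_N$ to $R_\infty$. By the fibrewise criterion for flatness, $M_N/\nn^i$ is a non-zero free $\mathcal S/\nn^i$-module for $i\le p^N$. It is killed by $\mm_{R_\infty}^{ai}$, where $a$ is the length of $\widehat T/(y)$.

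Fix a non-principal ultrafilter $\mathcal U$ on the integers $N$, and let $\kappa^*$ be the ultrapower of $\kappa$. We obtain a local homomorphism
\[ \mathcal S^*=\kappa^*\br{y,s,z}\to R^*=R_\infty\widehat\otimes_\kappa\kappa^* \]
and an $R^*$-module $M^*=\varprojlim_i\prod_{\mathcal U}M_N/\nn^i$, which is faithfully flat over $\mathcal S^*$. By the regularity noted at the start and the normality of $B_{\mathrm{red}}$, the space $\Spec R^*$ is irreducible. Moreover $\dim R^*\le\dim\mathcal S^*$.

The module $M^*$ need not be finitely generated, so we argue as in Hochster's theory of solid modules \cite{Hoc}. The local cohomology $H^\bullet_\nn(M^*)$ is non-zero exactly in degree $\dim\mathcal S^*$. Each of its elements is killed by a power of $\mm_{R^*}$, so it is also the local cohomology at $\mm_{R^*}$. Hence $\dim R^*=\dim\mathcal S^*$, and local duality gives a non-zero map from $M^*$ to the canonical module of $R^*$. Its image $I$ is finitely generated, and has full support because $\Spec R^*$ is irreducible.

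Lift $f$ to $R_\infty$ for each $N$. These lifts define $f^*\in R^*$, and $f^*M^*\subset(s,z)M^*+\nn^iM^*$ for all $i$. So $f^*I\subset(s,z)I$, and $f^*$ is nilpotent modulo $(s,z)$. The limit map $R^*\to\widehat\RR\widehat\otimes_\kappa\kappa^*$ kills $(s,z)$ and sends $f^*$ to $f$. Thus $f$ is nilpotent.
\end{proof}

\subsection{Finding generic arcs}
Let $\fg$ now carry the action through $\bar r$, and put $h^2=h^2(G_{L,p},\fg)$. The ring $R^\square/\varpi$ is the quotient by $h^2$ equations of a power series ring $P$ over $k$, whose tangent space is $Z^1(G_{L,p},\fg)$. The Euler characteristic formula gives $\dim P=n^2+\beta+h^2$.

\begin{lem}\label{generic}
There is a constant $C$, independent of $L/L_0$, such that every non-empty closed subset of $\Spec R^\square/\varpi$ of codimension less than $d/C-C$ in $\Spec P$ contains a generic arc.
\end{lem}
\begin{proof}
The image $H$ of $\bar r$ has order bounded independently of $L$. Let $N$ be the maximal elementary abelian $p$-quotient of $\ker\bar r\subset G_{L,p}$. Choose $c\in H$ conjugate to complex conjugation at no fewer than $d/|H|$ real places. The module $\Fp[H](1-c)$ is projective. For each of its simple quotients $V$, the Euler characteristic formula gives $h^1(G_{L,p},V)\ge d/|H|$. By inflation-restriction, $\dim\Hom_H(N,V)\ge d/|H|-C$.

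Hence $N$ has a direct summand $(\Fp[H](1-c))^{2m}$ with $m\ge d/C-C$. Lift its generators to $\gamma_1,\dots,\gamma_{2m}\in\ker\bar r$. Evaluation at these elements is a linear map
\[ Z^1(G_{L,p},\fg)\to(\fg^{c=-1})^{2m}, \]
whose cokernel has dimension at most $h^2(H,\fg)\le C$.

Over $\bar k$ we may identify $\fg^{c=-1}$ with the symmetric matrices. Call a pair of them \emph{good} if each has $\Fp$-linearly independent eigenvalues and together they generate $M_n$. This is a non-empty open condition, invariant under scaling. So the cocycles $x$ for which no pair $(x(\gamma_{2i-1}),x(\gamma_{2i}))$ is good form a cone of codimension at least $m-C$.

The tangent cone of a closed subset of smaller codimension contains a cocycle $x$ with a good pair. On the blow-up of the subset at its closed point, choose a curve through $[x]$ which is not contained in the exceptional divisor. Its normalisation is an arc along which, after scaling $x$,
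\[ \rho(\gamma_i)\equiv1+t^ax(\gamma_i)\pmod{t^{a+1}} \]
for some $a\ge1$. For the two indices of the good pair, the eigenvalues of $\rho(\gamma_i)$ are multiplicatively independent. Indeed, a relation may be assumed to have an exponent prime to $p$, and then gives an $\Fp$-linear relation among the eigenvalues of $x(\gamma_i)$. So each of the two matrices generates a dense subgroup of a maximal torus. These tori generate a connected irreducible subgroup of $\GL_n$ of rank $n$, which must be $\GL_n$.
\end{proof}

\begin{thm}\label{proaut}
There is an abelian $p$-extension $L/L_0$ for which the image of $\Spec\RR^{\mathrm{pol}}/\varpi$ in $\Spec\RR$ is contained in $\Spec T$.
\end{thm}
\begin{proof}
By Proposition \ref{small} we may choose $L$ with $n^2+2h^2<d/C-C$. By Theorem \ref{nondeg}, $T/\varpi$ has dimension $\beta$. Lemmas \ref{dimT} and \ref{framed} then give an irreducible closed subset $Z_0\subset\Spec R^\square/\varpi$ of dimension at least $\beta$ which maps into $\Spec T$. Its codimension in $\Spec P$ is at most $n^2+h^2$.

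Any irreducible component $Z$ of $\Spec R^\square/\varpi$ has codimension at most $h^2$. Since $P$ is regular, $Z\cap Z_0$ has codimension at most $n^2+2h^2$. By Lemma \ref{generic} it contains a generic arc. By Proposition \ref{patch}, $Z$ maps into $\Spec T$. Finally, $\Spec R^\square\to\Spec\RR^{\mathrm{pol}}$ is surjective by Lemma \ref{framed}.
\end{proof}

\section{The dimension of global deformation rings}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R=(R^{\ps}_{\Thetabar}/\varpi)_{\mathrm{red}}$, with universal pseudocharacter $\Theta$, and let $\tau$ be a faithful representation of $G$. Let $V$ be the determinant of $G_\QQ$ induced from $\tau\circ\Theta$. To define it, induce the representations at the minimal primes of $R$; the characteristic polynomials of the results have coefficients in $R$. After adding a trivial summand if necessary, the dimension $m$ of $V$ is prime to $p$. Put $n=2m$.

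We claim that for $\ell\ne p$ an open subgroup of the inertia group at $\ell$ lies in the kernel of $V$. On an open subgroup of $G_\QQ$, the determinant $V$ factors through a pro-$p$ group. There inertia has a topological generator $\sigma$ which is conjugate to a proper power of itself. In the semisimple representation at a minimal prime of $R$, the eigenvalues of $\sigma$ are roots of unity which are residually trivial. So $\sigma$ is unipotent, and $\sigma^{p^a}=1$ once $p^a\ge m$. This proves the claim. Hence $V$ becomes unramified outside $p$ over a totally real field $F_0$.

Push $V$ forward along $\GL_m\times\GL_1\to\GSp_n$, using the multiplier $\cyc^{1-n}$. The underlying determinant is
\[ D=V\oplus V^\vee\cyc^{1-n}. \]
Let $\bar r_0$ be the residual symplectic representation of $G_{F_0,p}$, and choose $L$ as in Theorem \ref{proaut}. Pushing forward to $\GG_n$ gives a map $\RR^{\mathrm{pol}}\to R$. Since $R$ is reduced, Theorem \ref{proaut} shows that $\RR\to R$ factors through $T$. By Lemma \ref{finite} the map $T\to R$ is finite. Choose $N$ with $\mm_R^N\subset\mm_TR$.

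Take $\epsilon$ as in Theorem \ref{nondeg}(3). For each place $v\mid p$ of $F$, apply Theorem \ref{local} to $R^{\ps}_v$, with the representation $\tau$, with $J=n$ and with $\epsilon/N$. We obtain
\[ c=\sum_{v\mid p}[F_v:\Qp]\,b_G=[F:\QQ]\,b_G \]
elements $a_1,\dots,a_c$. By Nakayama's lemma it suffices to show that $R/(a_1,\dots,a_c)$ is artinian.

Suppose that it is not. Then there is a prime $\qq$ containing the $a_i$ with $\dim R/\qq=1$. Its preimage $\pp$ in $T$ is not maximal. Every characteristic $p$ point $y$ of $T/\pp$ extends to the normalisation $k'\br t$ of $R/\qq$. Writing $r_A(y)$ for the invariant $r(y)$ computed in a ring $A$, we have
\[ r_T(y)\le N\,r_R(y)\le N\,r_{R^{\ps}_v}(y). \]
So Theorem \ref{local} gives $|h_j(\tau\circ\Theta|_{G_{F_v}},y)|\le(\epsilon/r_T(y))^j$ for $j\le n$. If the map to $k'\br t$ kills the maximal ideal of $R^{\ps}_v$, the left hand side is simply zero.

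On a small open subgroup of a decomposition group at $p$, the determinant $D$ is a sum of trivial characters, of conjugates of the $\tau\circ\Theta|_{G_{F_v}}$, and of their duals. By Proposition \ref{hitchin}(1) we may compute $h_j(D,y)$ using the corresponding sums of lifts. Conjugation and duality preserve $|\sigma_j|$. So the same bound holds for the restriction of $D$ to every place of $E$ above $p$. Thus $\pp$ is $\epsilon$-degenerate, which contradicts Theorem \ref{nondeg}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mazur}]
Put $\fg_1=\Lie G_1\otimes\kappa$. Obstruction theory gives a presentation
\[ R^{\square,\psi}_\rho=A\br{x_1,\dots,x_a}/(f_1,\dots,f_b), \]
with $a=\dim Z^1(\Gamma,\fg_1)$ and $b=h^2(\Gamma,\fg_1)$. Since $\rho$ is totally odd, the Euler characteristic formula gives $a-b=\dim G_1+[F:\QQ]\,b_{G_1}$. It is enough to prove that $R'=R^{\square,\psi}_\rho\otimes_A\kappa$ has dimension at most $a-b$. For then $f_1,\dots,f_b$, together with $\varpi$ if $A=\OO$, form a regular sequence.

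Choose a central torus $Z$ of $G^0$, normal in $G$, such that $G_1\times Z\to G^0$ is an isogeny. Put $\overline G=G/Z$. Then $b_{\overline G}=b_{G_1}$, and $G\to\overline G\times G/G_1$ is finite. Let $R''$ be the deformation ring over $\kappa$ of the $\overline G$-pseudocharacter of $\rho$. Theorem \ref{main} gives $\dim R''\le[F:\QQ]\,b_{G_1}$. When $\kappa=\OO[1/p]$ we use here that $R''$ is a completed local ring of a generic fibre \cite[Corollary 7.6]{PQ1}.

Consider a prime in the closed fibre of $R''\to R'$. The representation at this prime has the same $\overline G$-pseudocharacter as $\rho$. Since $\rho$ is irreducible, the two become conjugate in $\overline G$. They also agree in $G/G_1$. Evaluation at finitely many elements of $\Gamma$ embeds $\Spec R'$ into the completion of a power of $G$ at a point. Under this embedding the closed fibre lies in a finite cover of a single $\overline G^0$-orbit, so it has dimension at most $\dim G_1$. Hence $\dim R'\le\dim R''+\dim G_1\le a-b$.
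\end{proof}

\begin{thebibliography}{99}
\bibitem{All} P. Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019).
\bibitem{AlC} P. Allen, F. Calegari, \emph{Finiteness of unramified deformation rings}, Algebra Number Theory 8 (2014).
\bibitem{ACC} P. Allen et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem{And} M. Andr\'e, \emph{Localisation de la lissit\'e formelle}, Manuscripta Math. 13 (1974).
\bibitem{AW} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem{ArC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
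\bibitem{BMR} M. Bate, B. Martin, G. R\"ohrle, \emph{A geometric approach to complete reducibility}, Invent. Math. 161 (2005).
\bibitem{BeCh} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem{BeCo} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem{Boe} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).
\bibitem{BIP} G. B\"ockle, A. Iyengar, V. Pa\v{s}k\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).
\bibitem{Car} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414, 2014.
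\bibitem{CC} F. Cherbonnier, P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Don} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992).
\bibitem{DPS1} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.
\bibitem{DPS2} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. reine angew. Math. 801 (2023).
\bibitem{EM} K. Emerson, S. Morel, \emph{Comparison of different definitions of pseudocharacters}, arXiv:2310.03869.
\bibitem{EP} M. Emerton, V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).
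\bibitem{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{Gou} F. Gouv\^ea, \emph{Deformations of Galois representations}, IAS/Park City Math. Ser. 9, 2001.
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES 24 (1965).
\bibitem{Hoc} M. Hochster, \emph{Solid closure}, Contemp. Math. 159, 1994.
\bibitem{KN} D. Kriz, A. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, Int. Press, 2011.
\bibitem{Lau} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
\bibitem{Mar} B. Martin, \emph{Reductive subgroups of reductive groups in nonzero characteristic}, J. Algebra 262 (2003).
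\bibitem{Maz} B. Mazur, \emph{Deforming Galois representations}, in: Galois groups over $\QQ$, MSRI Publ. 16, 1989.
\bibitem{Nek} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem{PQ1} V. Pa\v{s}k\=unas, J. Quast, \emph{Deformations of pseudocharacters and Mazur's finiteness condition}, arXiv preprint, 2025.
\bibitem{PQ2} V. Pa\v{s}k\=unas, J. Quast, \emph{On local Galois deformation rings: generalised reductive groups}, Forum Math. Pi 14 (2026), e15.
\bibitem{Qua} J. Quast, \emph{Deformations of $G$-valued pseudocharacters}, arXiv:2310.14886.
\bibitem{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{Sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980).
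\bibitem{Ses} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977).
\bibitem{SW1} C. Skinner, A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem{SW2} C. Skinner, A. Wiles, \emph{Base change and a problem of Serre}, Duke Math. J. 107 (2001).
\bibitem{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
\bibitem{Tat} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.
\bibitem{Tay} R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).
\bibitem{Th1} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).
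\bibitem{Th2} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).
\bibitem{Ven} O. Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. 4 (2002).
\bibitem{Win} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'ENS 16 (1983).
\bibitem{Zha} X. Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.
\end{thebibliography}
\end{document}
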